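\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\DeclareMathOperator{\CO}{CO}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\lk}{lk}

\title{Quasiconvex orderings, hyperbolic groups, and rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

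\begin{abstract}
We show that every cubulated hyperbolic group has a finite index subgroup that acts faithfully on the circle by $C^{1+\alpha}$ diffeomorphisms, in such a way that every nearby action by homeomorphisms is semi-conjugate to it. This applies to closed hyperbolic manifolds in every dimension. The actions come from circular orders whose arcs are quasiconvex. We prove that such an order on a torsion-free hyperbolic group is always isolated, and that it can exist only if the Euler characteristic is odd.

As an application, we construct one-ended hyperbolic groups $G$ of arbitrarily large dimension such that $G$ has an isolated circular order and $G\times\Z$ has a finitely generated positive cone.
\end{abstract}

\section{Introduction}

Let $G$ be a countable group. A \emph{circular order} on $G$ is a left-invariant way of arranging its elements cyclically, and these orders form a compact, totally disconnected space $\CO(G)$. Each of them is induced by an orbit of a canonical action on the circle, its \emph{dynamical realization}. Mann and Rivas \cite{MR} proved that an order is isolated in $\CO(G)$ exactly when this action is rigid. Here an action $\rho\colon G\to\Homeo_+(S^1)$ with basepoint $x_0$ is \emph{rigid} if, for every $\rho'$ close enough to $\rho$, some continuous degree one monotone map $h$ fixes $x_0$ and satisfies $\rho(g)\circ h=h\circ\rho'(g)$ for all $g\in G$.

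They also showed that the isolated orders on a free group are those with ping-pong dynamics, produced examples in every even rank, and predicted that many other groups would have isolated orders. Malicet, Mann, Rivas and Triestino \cite{MMRT} later showed that free groups of odd rank have none.

Which groups admit faithful rigid actions on the circle? The familiar examples come from low-dimensional geometry: Schottky groups, the modular group \cite{Mat20}, Fuchsian surface groups and their finite lifts \cite{Mat87,Mann}, and $3$--manifolds with skew Anosov flows \cite{BM}. For surface groups, Mann and Wolff \cite{MW} proved that a stronger form of rigidity occurs only for geometric actions. One might therefore expect the group of a closed hyperbolic $10$--manifold to have no faithful rigid action at all. Our aim is to show that the phenomenon found in \cite{MR} has no restriction on dimension, and to identify the mechanism behind it.

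\subsection*{Statement of results.}

A group is \emph{cubulated} if it acts properly and cocompactly on a CAT(0) cube complex. Cubulated hyperbolic groups include the fundamental groups of all closed hyperbolic $3$--manifolds \cite{BW}, the cocompact arithmetic lattices of simplest type in $\Isom(\Hy^n)$ for every $n$ \cite{BHW}, and the finitely presented $C'(1/6)$ groups \cite{Wise}.

\begin{theorem}\label{rigid thm}
Every cubulated hyperbolic group $\Gamma$ has a torsion-free finite index subgroup $G$ with a rigid action on $S^1$ whose basepoint has trivial stabilizer. This action is by $C^{1+\alpha}$ diffeomorphisms for some $\alpha>0$. If $\Gamma$ is also a cocompact lattice in $\Isom(\Hy^n)$, one can take any $\alpha<1/(n-1)$.
\end{theorem}

The regularity is of independent interest. Faithful $C^1$ actions can be obtained by embedding a finite index subgroup in a right-angled Artin group \cite{Agol,HW} and using residual nilpotence \cite{FF}. That method gives no H\"older control: the right-angled Artin group $(F_2\times F_2)*\Z$ has no faithful $C^{1+\alpha}$ action on a compact interval \cite{KKR}.

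\begin{theorem}\label{isolated thm}
The following hyperbolic groups have isolated circular orders. In i) and ii), $G$ is a suitable torsion-free finite index subgroup of an arbitrary non-elementary cubulated hyperbolic group.
\begin{enumerate}[nosep,label=\roman*)]
\item The free product $G*\Z$.
\item The double $G*_HG$, for every proper malnormal quasiconvex subgroup $H$ with $\chi(H)$ odd.
\item The kernel of the map from a graph product of nontrivial finite groups of odd order to their direct product, when the graph is finite, is not complete, and has no induced $4$--cycle.
\end{enumerate}
\end{theorem}

The groups in iii) are cocompact lattices in right-angled buildings. In ii) one can always take $H\cong F_2$ \cite{Kap}. Starting from a closed hyperbolic $n$--manifold, this gives one-ended hyperbolic groups of arbitrarily large cohomological dimension with isolated circular orders.

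\paragraph{Quasiconvex orders.}
Both theorems rest on one definition. Call a circular order on a hyperbolic group \emph{quasiconvex} if its arcs are uniformly quasiconvex subsets of the Cayley graph.

\begin{theorem}\label{general thm}
Let $c$ be a quasiconvex circular order on a nontrivial torsion-free hyperbolic group $G$. Then $c$ is isolated, it is induced by an orbit of a $C^{1+\alpha}$ action for some $\alpha>0$, and the Euler characteristic $\chi(G)$ is odd.
\end{theorem}

On a free group the quasiconvex orders are exactly the isolated ones (Example \ref{free ex}). So the restriction to even rank in \cite{MMRT} is a case of a parity theorem for all torsion-free hyperbolic groups. We do not classify the isolated orders of other groups; see Section \ref{questions sec}.

\paragraph{Linear orders.}
Su \cite{Su} recently proved that $F_{2n}\times\Z$ has a left order whose positive cone is finitely generated as a semigroup. Our construction gives many more such groups.

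\begin{corollary}\label{cone cor}
If $E$ is any of the groups in Theorem \ref{isolated thm}, then $E\times\Z$ has a finitely generated positive cone, and hence an isolated left order.
\end{corollary}

\paragraph{Earlier ideas.}
That expansion implies stability is a principle of Sullivan \cite{Sul}, although our proof of rigidity is different. The coarse geometry of positive cones is studied in \cite{AABR}. The gluing construction in Section \ref{construct sec} is a relative of Klein--Maskit combination on the circle \cite{Mat14,Car} and of the orders on trees in \cite{DS}. Smoothing an action by prescribing the lengths of wandering intervals goes back to Denjoy; compare \cite{DKN}. The deep inputs are theorems of Agol \cite{Agol} and of Groves and Manning \cite{GM}, which are stated in \S\ref{cube sec}.

\section{Background material}\label{background sec}

\paragraph{Circular orders on sets.}
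A circular order on a set $\Omega$ is an alternating function $c\colon\Omega^3\to\{0,\pm1\}$ that vanishes exactly on triples with a repeated entry and satisfies
$$c(y,z,w)-c(x,z,w)+c(x,y,w)-c(x,y,z)=0.$$
For $x\ne y$, the open \emph{arc} $(x,y)$ is $\{z: c(x,z,y)=1\}$. Closed and half-open arcs are obtained by adding endpoints. A map between circularly ordered sets is \emph{monotone} if it preserves $c$ on every triple with distinct images.

For each $x$, the set $\Omega\setminus\{x\}$ is linearly ordered. Call a nonempty subset $A\subset\Omega$ \emph{discrete} if, for every $x\in\Omega$, the set $A\setminus\{x\}$ is empty or has a first and a last element in this linear order. Then $A$ has a successor permutation $a\mapsto a^+$, and $\Omega\setminus A$ is the disjoint union of the arcs $(a,a^+)$. We call these the \emph{blocks} of $A$. If $A=\{a\}$, we put $a^+=a$, and the only block is $\Omega\setminus\{a\}$.

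\paragraph{Hyperbolic groups.}
We use the basic theory of hyperbolic groups and quasiconvex subgroups, for which see \cite{BH}.

\begin{convention}
Unless stated otherwise, $G$ is a torsion-free hyperbolic group. An \emph{ordered $G$--set} is a free $G$--set $\Omega$, with finitely many orbits and at least three points, together with an invariant circular order.
\end{convention}

Several orbits are needed in order to pass to subgroups. We give $\Omega$ the path metric $d$ of a connected, locally finite, $G$--invariant graph with vertex set $\Omega$. Fix $\delta$ so that geodesic triangles are $\delta$--slim and the four point inequality holds with error $2\delta$. A subset $W$ is \emph{$R$--quasiconvex} if every vertex of a geodesic between two of its points is within $R$ of $W$. The Rips complex $P_D(W)$ has a simplex for each nonempty subset of $W$ of diameter at most $D$.

\begin{lemma}[Rips]\label{rips lem}
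If $W$ is nonempty and $R$--quasiconvex, and $D\ge4\delta+2R+2$ is an even integer, then $P_D(W)$ is contractible.
\end{lemma}

\begin{proof}
Fix $o\in W$. Given a finite subcomplex, let $v$ be a vertex of it farthest from $o$. If $d(v,o)\le D/2$, the subcomplex lies in a simplex. Otherwise let $u$ be at distance $D/2$ from $v$ on a geodesic to $o$, and choose $v'\in W$ within $R$ of $u$. If $x$ is a vertex of the subcomplex with $d(x,v)\le D$, the four point inequality gives $d(x,u)\le D/2+2\delta$, so $d(x,v')\le D$. Thus we can homotope the subcomplex by moving $v$ to $v'$. As $v'$ is closer to $o$ than $v$ is, this process terminates.
\end{proof}

\paragraph{Quasiconvex orders.}

\begin{definition}
An ordered $G$--set is \emph{quasiconvex} if there is an $R$ such that, for all $x\neq y$, every vertex of every geodesic from $x$ to $y$ is within $R$ of the arc $[x,y]$.
\end{definition}

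Equivalently, all arcs are $R$--quasiconvex. By the Morse lemma, the choice of graph affects only the constant. For the same reason quasiconvexity is preserved by \emph{subdivision}, meaning the equivariant insertion of finitely many new points next to each old one.

\begin{lemma}[Restriction]\label{restrict lem}
Let $\Omega$ be a quasiconvex ordered $G$--set, $o\in\Omega$, and $H\subset G$ a quasiconvex subgroup. For all large $r$, the $r$--neighborhood $A$ of $Ho$ is a quasiconvex ordered $H$--set, and $A$ is discrete in $\Omega$.
\end{lemma}

\begin{proof}
Suppose $Ho$ is $\kappa$--quasiconvex, and take $r\ge R+\kappa+2\delta$ with $|A|\geq 3$. Let $p$ lie on a geodesic from $x$ to $y$, with
$$d(p,x)>d(x,Ho)+2\delta,\qquad d(p,y)>d(y,Ho)+2\delta.$$
By slimness of quadrilaterals $p$ is within $\kappa+2\delta$ of $Ho$, and so $p$ is within $R$ of $[x,y]\cap A$.

If $x,y\in A$, the remaining points of the geodesic are within $r+2\delta$ of $x$ or $y$. Hence the arcs of $A$ are uniformly quasiconvex in $\Omega$. Since $H$ is quasi-isometrically embedded, $A$ is a quasiconvex ordered $H$--set.

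Now fix any $x\in\Omega$, and apply the first paragraph with $p$ at a fixed large distance from $x$. We find that, for all but finitely many $a\in A$, the arc $(x,a]$ meets a fixed finite subset of $A$. So $A\setminus\{x\}$ has a first element. Symmetrically, it has a last one.
\end{proof}

Taking $H=G$ shows that every point of $\Omega$ has a successor and a predecessor. The successor permutation $\sigma$ commutes with $G$, so it moves points a bounded distance. We write $k(\Omega)$ for the number of cycles of $\sigma$ on the finite set $G\backslash\Omega$.

\begin{remark}\label{one orbit rk}
A nontrivial group $G$ has a quasiconvex circular order if and only if it has a quasiconvex ordered set with $k(\Omega)=1$. Indeed, if $k(\Omega)=1$, every point is a bounded number of steps of $\sigma$ past a point of the orbit $Go$. The order induced on $Go$ is therefore quasiconvex. The converse is immediate.
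\end{remark}

\section{The dynamics of quasiconvex orders}\label{dynamics sec}

Throughout this section $(\Omega,c)$ is a quasiconvex ordered $G$--set with constant $R$, and $D$ is as in Lemma \ref{rips lem}. We also take $D\ge d(x,\sigma x)$ for all $x$. The three subsections prove the three assertions of Theorem \ref{general thm}.

\subsection{Isolation}

\begin{lemma}\label{chain lem}
For $x\ne y$ there is a sequence $x=x_0,x_1,\dots,x_\ell=y$, increasing in the arc $[x,y]$, with $d(x_i,x_{i+1})\le D$ for all $i$.
\end{lemma}

\begin{proof}
If $d(x,y)>2R+1$, choose $z\in[x,y]$ within $R$ of a middle vertex of a geodesic from $x$ to $y$. Then $d(x,z)$ and $d(z,y)$ are both smaller than $d(x,y)$, and we conclude by induction.
\end{proof}

\begin{proposition}[Local to global]\label{local prop}
Let $c'\colon\Omega^3\to[-1,1]$ be an alternating cocycle that agrees with $c$ on all triples of diameter at most $D$. Then $c'=c$.
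\end{proposition}

\begin{proof}
Put $u=c-c'$, fix $o\in\Omega$, and let $a(x,y)=u(o,x,y)$. Then $u(x,y,z)=a(x,y)+a(y,z)+a(z,x)$. So $a$ restricts to a $1$--cocycle on $P_D(\Omega)$, which is contractible. Subtracting the coboundary of a function on $\Omega$, we get an antisymmetric function $b$ that vanishes on pairs at distance at most $D$ and satisfies
$$u(x,y,z)=b(x,y)+b(y,z)+b(z,x).$$
Given $x\neq y$, take a sequence as in Lemma \ref{chain lem}. For $i\ge1$ we have
$$b(x,x_i)-b(x,x_{i+1})=u(x,x_i,x_{i+1})=1-c'(x,x_i,x_{i+1})\ge0.$$
Thus $b(x,y)\le b(x,x_1)=0$. Exchanging $x$ and $y$ gives $b=0$.
\end{proof}

There are finitely many orbits of triples of diameter at most $D$. In the case $\Omega=G$, the proposition therefore shows that $c$ is isolated in $\CO(G)$.

\begin{example}\label{free ex}
For a free group the converse holds. If $c$ is isolated, then by \cite[Theorem 1.5]{MR} its dynamical realization has disjoint closed ping-pong domains, each a finite union of intervals missing the basepoint. So as one goes around the order, the first letter of a reduced word changes only finitely often. Each change occurs across an interval free of orbit points, which in a dynamical realization lies between two consecutive elements. Hence there is a finite set meeting every arc $[x,y]$ for which the geodesic from $x$ to $y$ passes through the identity. By invariance, $c$ is quasiconvex.
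\end{example}

\subsection{A rigid action by diffeomorphisms}

We need a metric on $G$ with good behavior at infinity. There is a left-invariant, roughly geodesic metric, quasi-isometric to the word metric, whose Gromov products at the identity satisfy
\begin{equation}\label{strong eq}
e^{-(x|y)}\le e^{-(x|z)}+e^{-(z|y)}.
\end{equation}
For non-elementary $G$, a multiple of a Green metric has these properties \cite{BHM,NS}. If $G$ acts properly and cocompactly on a tree or on $\Hy^n$, so does the orbit metric \cite{NS}. Write $|g|$ for the distance to the identity. We transfer $|\cdot|$ and $(\cdot|\cdot)$ to $\Omega$ by an equivariant map $\Omega\to G$.

\begin{construction}[Realization]\label{real const}
Fix $s>1$ with $\sum_{x\in\Omega}e^{-s|x|}<\infty$. Join each $x$ to $\sigma x$ by a copy $I_x=\{x\}\times[0,1]$ of the unit interval. The union $O$ of these intervals is circularly ordered, and $G$ acts on it by $g(x,t)=(gx,t)$. Give $I_x$ the measure
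$$\exp\big(-s\big((1-t)|x|+t|\sigma x|\big)\big)\,dt.$$
The total mass is finite. Cumulative measure embeds $O$, preserving order, as an open subset of full measure in a circle. As $O$ is dense, the action extends to an action $\rho$ by homeomorphisms of this circle. We take any point of $\Omega$ as basepoint.
\end{construction}

For a cocompact lattice in $\Isom(\Hy^n)$, any $s>n-1$ is allowed.

\begin{proposition}\label{smooth prop}
The action $\rho$ is by $C^{1+1/s}$ diffeomorphisms.
\end{proposition}

\begin{proof}
Fix $g\in G$ and set $\beta(x)=|gx|-|x|=|g|-2(g^{-1}|x)$. Extend $\beta$ affinely over each $I_x$. On $O$, the derivative of $\rho(g)$ is $e^{-s\beta}$. Since $O$ is invariant and has full measure, $\rho(g)$ is a primitive of this function. As $\beta$ is bounded and $O$ is dense, it suffices to show that $\beta$ is $1/s$--H\"older on $O$.

Below, $C$ denotes constants that may depend on $g$. Since $0\le(g^{-1}|x)\le|g|$, inequality \eqref{strong eq} gives
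\begin{equation}\label{beta eq}
|\beta(x)-\beta(y)|\le Ce^{-(x|y)}\qquad(x,y\in\Omega).
\end{equation}
The density on $I_x$ is comparable to $e^{-s|x|}$, and $(x|\sigma x)\ge|x|-C$. So on a subinterval of $I_x$ of parameter length $\epsilon\leq 1$, the variation of $\beta$ is at most
$$C\epsilon e^{-|x|}\le C\big(\epsilon e^{-s|x|}\big)^{1/s},$$
as required.

Next let $x\ne y$ be points of $\Omega$. A geodesic from $x$ to $y$ has a vertex $p$ with $|p|\le(x|y)+C$. By quasiconvexity, the same bound, with a larger $C$, holds for some $z\in[x,y]$. The arc of the circle from $x$ to $y$ contains $I_z$ or $I_{\sigma^{-1}z}$, so its length is at least $C^{-1}e^{-s(x|y)}$. With \eqref{beta eq}, this gives the H\"older estimate for this arc. Every arc with endpoints in $O$ is a union of at most three arcs of the two kinds just treated.
\end{proof}

\begin{proposition}\label{rigid prop}
The action $\rho$ is rigid.
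\end{proposition}

\begin{proof}
Let $x_0,\dots,x_m$ represent the orbits in $\Omega\subset S^1$, with $x_0$ the basepoint. Given $\rho'$, define $\iota\colon\Omega\to S^1$ by $\iota(gx_i)=\rho'(g)(x_i)$, and let $c'$ be the pullback under $\iota$ of the circular order of $S^1$. This is an invariant alternating cocycle. If $\rho'$ is close to $\rho$, then $c'=c$ on triples of diameter at most $D$. By Proposition \ref{local prop}, $c'=c$ everywhere, so $\iota$ is an order embedding.

The arcs of the circle from $\iota(x)$ to $\iota(\sigma x)$ therefore have disjoint interiors, and $\rho'(G)$ permutes them freely. Map them equivariantly onto the intervals $I_x$ by orientation-preserving homeomorphisms. This map is monotone with dense image, so it extends uniquely to a continuous degree one monotone map $h$. By uniqueness $h$ is equivariant, and by construction it fixes $x_0$.
\end{proof}

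\begin{remark}[The boundary map]\label{boundary rk}
Let $K=S^1\setminus O$. If points $x_i\in\Omega$ converge to $\xi\in K$, then the short arcs between $x_i$ and $x_j$ eventually avoid any finite subset of $\Omega$. By quasiconvexity, $(x_i|x_j)\to\infty$. This defines an equivariant map $K\to\partial G$, analogous to the map of Cannon and Thurston \cite{CT}. If $G$ is non-elementary, it follows that $\rho$ has no finite orbit, and so has an exceptional minimal set $K_0\subset K$.

It also follows that all stabilizers are cyclic. For a closed hyperbolic manifold of dimension at least $3$, every orbit then has a one-ended Schreier graph. In class $C^2$, Duminy's theorem says that the orbit of an endpoint of a gap of $K_0$ has infinitely many ends \cite[\S3.4]{Navas}. So these actions cannot be made $C^2$.
\end{remark}

\subsection{The parity theorem}

\begin{theorem}\label{parity thm}
Every quasiconvex ordered $G$--set satisfies $k(\Omega)\equiv\chi(G)\pmod 2$.
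\end{theorem}

We use the following linear algebra. Let $V$ be a finite dimensional Euclidean space and $\partial$ an \emph{acyclic differential} on it, that is, an endomorphism whose kernel equals its image. The skew operator $\partial-\partial^T$ has square $-(\partial\partial^T+\partial^T\partial)$, so it is invertible. Hence $\dim V$ is even, and the Pfaffian of $\partial-\partial^T$ orients $V$. This orientation is constant along paths of acyclic differentials, and is natural under isometries.

\begin{proof}
The group $G$ acts freely on the contractible complex $P=P_D(\Omega)$, so $\chi(G)$ has the parity of the number $N$ of orbits of simplices. Orient the simplices invariantly, with the edge $\{y,\sigma y\}$ directed from $y$ to $\sigma y$. Each simplex $\Delta$ is a circularly ordered finite set. Let $\sigma_\Delta$ be its successor permutation.

Let $V$ have as orthonormal basis the orbits of pairs $(\Delta,x)$ with $x\in\Delta$. Define $\partial(\Delta,x)$ by the simplicial boundary, omitting the face that does not contain $x$. We will deform $\partial$ to two other differentials $\partial^+$ and $\partial^-$ and compare them. Three kinds of basis vectors play a special role:
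$$u_y=(\{y\},y),\qquad e^+_y=(\{y,\sigma y\},\sigma y),\qquad e^-_y=(\{y,\sigma y\},y).$$

\noindent\textit{Step 1.} Fix $x$. Give $(\Delta,x)$ the weight $\sigma_\Delta(x)$, an element of the linearly ordered set $\Omega\setminus\{x\}$, except that $u_x$ receives the maximal weight $\sigma^{-1}x$. Deleting a vertex never lowers the weight. Let $\partial^+$ be the part of $\partial$ that preserves weights. Rank the finitely many weights that occur, and conjugate $\partial$ by the diagonal map $t^{\mathrm{rank}}$. As $t$ decreases from $1$ to $0$, this gives a path of differentials from $\partial$ to $\partial^+$.

The differential $\partial^+$ is a direct sum of the pieces $e_y^+\mapsto u_{\sigma y}$ and of complexes $E_{x,y}$, one for each orbit of pairs $x\neq y$ such that the open arc $(y,x)$ is nonempty. Here $E_{x,y}$ is spanned by the simplices in $[y,x]$ that contain both $x$ and $y$. In other words, it is the chain complex of $P_D([y,x])$ relative to $P_D([y,x))\cup P_D((y,x])$. These last two complexes meet in $P_D((y,x))$, and all four are contractible by Lemma \ref{rips lem}. So $E_{x,y}$ is acyclic, and hence so is $\partial^+$. Acyclicity is an open condition, and the differentials with $t>0$ are conjugate. Thus the whole path is acyclic, and $\partial$ and $\partial^+$ give the same orientation.

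\smallskip
\noindent\textit{Step 2.} Using predecessors in place of successors, we get an acyclic differential $\partial^-$ that again gives this orientation. It is the sum of the pieces $e_y^-\mapsto-u_y$ and of the same complexes $E_{x,y}$, now with marked vertex $y$ in place of $x$.

\smallskip
\noindent\textit{Step 3.} Let $\Sigma$ be the isometry $(\Delta,x)\mapsto(\Delta,\sigma_\Delta x)$. It identifies the two copies of each $E_{x,y}$, sends $e_y^+$ to $e_y^-$, and fixes $u_y$. Let $\Theta$ send $u_{\sigma y}$ to $-u_y$ and fix the other basis vectors. Then $\Theta\Sigma$ conjugates $\partial^+$ to $\partial^-$, so $\det\Theta\cdot\det\Sigma=1$.

Each cycle of $\sigma$ on $G\backslash\Omega$ contributes $-1$ to $\det\Theta$, so $\det\Theta=(-1)^{k(\Omega)}$. Each orbit of simplices contributes $(-1)^{|\Delta|-1}$ to $\det\Sigma$, so $\det\Sigma=(-1)^{\dim V-N}=(-1)^N$. The theorem follows.
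\end{proof}

Since $k(\Omega)=1$ when $\Omega=G$, this completes the proof of Theorem \ref{general thm}.

\section{Circular orders on cubulated groups}\label{construct sec}

\subsection{A combination theorem}

Let $G$ act cocompactly and without inversions on a tree $T$, with quasiconvex vertex and edge stabilizers $G_v$ and $G_e$. Edges are oriented, and $\bar e$ is the reverse of $e$. We build an order for $G$ by interleaving orders for the vertex groups.

\begin{definition}
A \emph{splicing datum} consists of the following, chosen $G$--equivariantly.
\begin{enumerate}[nosep,label=\roman*)]
\item For each vertex $v$, a quasiconvex ordered $G_v$--set $\Omega_v$.
\item For each edge $e$ starting at $v$, a discrete subset $M_e\subset\Omega_v$ consisting of finitely many $G_e$--orbits. Points of these sets are \emph{markers}, and all other points are \emph{ordinary}. The sets $M_e$ must be disjoint, and no two markers may be consecutive in $\Omega_v$.
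\item Order isomorphisms $j_e\colon M_e\to M_{\bar e}$ such that $j_{\bar e}j_e$ is the predecessor map of $M_e$.
\end{enumerate}
\end{definition}

Let $\widehat\Omega$ be the disjoint union of the $\Omega_v$, and let $\Omega\subset\widehat\Omega$ be the set of ordinary points. Both are free $G$--sets with finitely many orbits. Let $j$ be the permutation of $\widehat\Omega$ that equals $j_e$ on $M_e$ and fixes ordinary points. Put $\tau=\hat\sigma j$, where $\hat\sigma$ is the successor map on each $\Omega_v$.

\begin{theorem}[Splicing]\label{splice thm}
A splicing datum determines a quasiconvex order on $\Omega$, for which $k(\Omega)$ is the number of cycles of $\tau$ on $G\backslash\widehat\Omega$.
\end{theorem}

\begin{proof}
\textit{Step 1: the order.} Let $e$ run from $v$ to $w$. We regard $m\in M_e$ as a placeholder for the block of $M_{\bar e}$ that follows $j(m)$. Sending this block to $m$ defines a map $\Omega_w\setminus M_{\bar e}\to M_e$. Because the marker sets are disjoint, these maps can be composed along reduced paths in $T$. We obtain projections $p_v$ to $\Omega_v$, equal to the identity on $\Omega_v$, and defined everywhere except on markers of edges that point toward $v$.

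For a finite subtree $S$, let $\Omega_S$ consist of the ordinary points over $S$ and the markers of edges leaving $S$. We order $\Omega_S$ by induction on $S$, so that $p_u$ is monotone for every $u\in S$. To add an edge $e$ from $v\in S$ to $w\notin S$, replace each $m\in M_e$ by the block that it stands for. The maps $p_u$ with $u\in S$ remain monotone.

To check $p_w$, note that the inserted blocks occur in the same circular order as in $\Omega_w$. Between the blocks following $j(m)$ and $j(m^+)$ lie exactly the points of $\Omega_S$ between $m$ and $m^+$. Since $j(j(m^+))=m$, the map $p_w$ sends these points to $j(m^+)$. This is the marker separating the two blocks in $\Omega_w$, so $p_w$ is monotone.

Three distinct ordinary points have distinct images under $p_u$, where $u$ is the median of their vertices in $T$. So their orientation does not depend on $S$, and is $G$--invariant. This defines the order on $\Omega$.

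If $x$ is ordinary, its successor in $\Omega$ is $\hat\sigma x$ when that point is ordinary, and is $\hat\sigma j\hat\sigma x$ otherwise. This is the first return map of $\tau$ to $\Omega$. Every cycle of $\tau$ contains an ordinary point, so the formula for $k(\Omega)$ follows.

\smallskip
\noindent\textit{Step 2: arcs contain chains of quasiconvex sets.} We work in an invariant graph on $\widehat\Omega$, which is quasi-isometric to one on $\Omega$. All bounds below depend only on the datum and this graph.

Let $x\ne y$ be ordinary points, and let $v_0,\dots,v_\ell$ be the path in $T$ between their vertices. The points $p_{v_i}(x)$ and $p_{v_i}(y)$ are distinct. Put
$$J_i=[p_{v_i}(x),p_{v_i}(y)]\subset\Omega_{v_i}.$$
These sets are uniformly quasiconvex in $\widehat\Omega$, because the vertex groups are quasiconvex in $G$. The ordinary points of $J_i$ lie in $[x,y]$, and each marker in $J_i$ is next to one of them. It therefore suffices to show that a geodesic from $x$ to $y$ stays near $\bigcup J_i$.

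Let $e$ run from $v_i$ to $v_{i+1}$, and let $m=p_{v_i}(y)\in M_e\cap J_i$. The arc $J_{i+1}$ starts at a point of $M_{\bar e}$ and ends in the block following $j(m)$, so it contains $j(m)$. By equivariance, $j$ moves points a bounded distance. Thus consecutive sets $J_i$ come within a bounded distance of each other. By slimness of polygons, a union of at most $L$ consecutive sets $J_i$ is $Q(L)$--quasiconvex for some function $Q$.

\smallskip
\noindent\textit{Step 3: quasiconvexity.} The map $\widehat\Omega\to T$ is Lipschitz, and the sets $M_e$ are uniformly quasiconvex. The edges of our graph that join the two sides of an edge $e$ of $T$ form finitely many $G_e$--orbits. Hence any path crossing from one side to the other comes within a bounded distance of $M_e$.

Let $z$ be a vertex of a geodesic from $x$ to $y$, and let $v_i$ be the vertex of the path closest to the image of $z$ in $T$. Fix a large $L$. Let $e$ run from $v_{i-L}$ to $v_{i-L-1}$, and let $f$ run from $v_{i+L}$ to $v_{i+L+1}$. The geodesic has a point $a$ near $M_e$ before $z$, and a point $b$ near $M_f$ after $z$. The set $J_{i-L}\cup\dots\cup J_{i+L}$ contains points $a'\in M_e$ and $b'\in M_f$. (If $e$ does not exist, take $a=a'=x$ and start the union at $J_0$. Treat $f$ similarly.)

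Geodesics from $a$ to $a'$ and from $b$ to $b'$ stay near $M_e$ and $M_f$. For $L$ large enough, independently of $x,y,z$, they are therefore more than $2\delta$ from $z$. By slimness of quadrilaterals, $z$ is within $2\delta$ of a geodesic from $a'$ to $b'$. So $z$ is within $2\delta+Q(2L+1)$ of $\bigcup J_i$.
\end{proof}

To apply the theorem, one needs the orders at the two ends of each edge to agree on the edge group. We arrange this by taking all of them from a single group.

\begin{corollary}\label{hom cor}
Let $G$ act on $T$ as above, and let $\bar G$ be a torsion-free hyperbolic group with a quasiconvex ordered set $\bar\Omega$. Suppose that a homomorphism $\phi\colon G\to\bar G$ is injective, with quasiconvex image, on each vertex group. Then $G$ has a quasiconvex ordered set.
\end{corollary}

\begin{proof}
Let $G$ act on $\bar\Omega$ through $\phi$. Apply Lemma \ref{restrict lem} to representatives of the orbits of edges, and then, with larger radii, to those of vertices. We get equivariant families of discrete subsets $A_e=A_{\bar e}$ and $A_v$ of $\bar\Omega$, which are quasiconvex ordered sets for $G_e$ and $G_v$, with $A_e\subset A_v$ whenever $e$ starts at $v$.

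The pairs $(e,a)$ with $e$ starting at $v$ and $a\in A_e$ form finitely many $G_v$--orbits. As $G_v$ acts freely on $A_v$, each $a$ occurs in only finitely many pairs. For each pair insert, just before $a$, a marker $m_e(a)$ followed by a new ordinary point. Doing this equivariantly gives a subdivision $\Omega_v$ of $A_v$. Choose an invariant orientation of $T$, and for positively oriented $e$ set
$$j(m_e(a^+))=m_{\bar e}(a),\qquad j(m_{\bar e}(a))=m_e(a),$$
where $a^+$ is the successor in $A_e$. This is a splicing datum.
\end{proof}

\subsection{Proof of Theorem \ref{rigid thm}}\label{cube sec}

We use the following two results. For cube complexes and Salvetti complexes, see \cite{HW}.

\begin{theorem}[Agol \cite{Agol}, with Haglund--Wise \cite{HW}]\label{agol thm}
If a hyperbolic group acts properly and cocompactly on a CAT(0) cube complex $X$, then it has a torsion-free finite index subgroup $G$ such that $G\backslash X$ is special. That is, the hyperplanes of $G\backslash X$ are embedded and two-sided, and the natural map to the Salvetti complex of their crossing graph is a local isometry.
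\end{theorem}

\begin{theorem}[Groves--Manning \cite{GM}]\label{gm thm}
Let a hyperbolic group $G$ act cocompactly on a CAT(0) cube complex $X$, with quasiconvex and virtually special cell stabilizers. Then there is a normal subgroup $N$ such that $N\backslash X$ is a CAT(0) cube complex, the group $G/N$ is hyperbolic, and its action on $N\backslash X$ is proper and cocompact.
\end{theorem}

By Propositions \ref{smooth prop} and \ref{rigid prop}, Theorem \ref{rigid thm} follows from the next statement.

\begin{theorem}\label{exist thm}
Every cubulated hyperbolic group has a torsion-free finite index subgroup with a quasiconvex ordered set.
\end{theorem}

\begin{proof}
An \emph{$m$--coloring} of a cube complex assigns one of the colors $1,\dots,m$ to each hyperplane, so that crossing hyperplanes have different colors. By Theorem \ref{agol thm}, a finite index subgroup preserves a coloring: use the hyperplanes of the special quotient as colors. We prove the theorem, by induction on $m$, for hyperbolic groups acting properly and cocompactly on a CAT(0) cube complex $X$ and preserving an $m$--coloring. If $m=0$, the group is finite. We take the trivial subgroup and a three point ordered set.

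Let $m\ge1$, and pass to a subgroup $G$ as in Theorem \ref{agol thm}. The hyperplanes of color $m$ are disjoint, so they are dual to a tree $T$. The action on $T$ is cocompact and without inversions. A vertex $v$ corresponds to a component $Y_v$ of the union of the cubes with no edge of color $m$. This is a convex subcomplex, on which $G_v$ acts freely and cocompactly. Edge groups act cocompactly on hyperplanes. So all vertex and edge groups are quasiconvex.

Let $X'$ be the CAT(0) cube complex dual to the remaining hyperplanes. It is obtained from $X$ by collapsing the directions of color $m$, and $G$ acts on it cocompactly. The preimage in $X$ of the center of a cube of $X'$ is a convex tree. The translates of this tree are disjoint and form a locally finite family, so its stabilizer acts on it cocompactly. Thus the cell stabilizers of $X'$ are quasiconvex free groups, and Theorem \ref{gm thm} applies. We get a hyperbolic quotient $\phi\colon G\to G/N$ acting properly and cocompactly on $\bar X=N\backslash X'$.

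We claim that $\phi$ embeds each $G_v$ as a quasiconvex subgroup. Let $S$ be the Salvetti complex associated to $G\backslash X$, and let $S'\subset S$ be the subcomplex spanned by the generators of color less than $m$. The composition of $X\to S$ with the retraction $S\to S'$ is $G$--invariant and factors through $X'$, hence through $\bar X$. The resulting composition
$$Y_v\longrightarrow\bar X\longrightarrow S'$$
is a local isometry, which means that it embeds each vertex link as a full subcomplex. The first map then has the same property. A local isometry between CAT(0) cube complexes is an isometric embedding. Since $G_v$ acts freely and cocompactly on $Y_v$, the claim follows.

The complex $\bar X$ inherits an invariant $(m-1)$--coloring. By induction, some torsion-free finite index subgroup $\bar G$ of $G/N$ has a quasiconvex ordered set. Now apply Corollary \ref{hom cor} to the action of $\phi^{-1}(\bar G)$ on $T$.
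\end{proof}

\subsection{Proof of Theorem \ref{isolated thm}}

To get an order on the group itself, we must reduce $k(\Omega)$ to $1$. In this subsection, a \emph{cycle} of a splicing datum is a cycle of $\tau$ on $G\backslash\widehat\Omega$. We use the fact that multiplying a permutation by a cyclic permutation of points from distinct cycles merges those cycles into one.

\begin{lemma}\label{free lem}
If $G$ has a quasiconvex ordered set and $\chi(G)$ is even, then $G*\Z$ has a quasiconvex circular order.
\end{lemma}

\begin{proof}
By Theorem \ref{parity thm}, the ordered set has $k=2p$ for some $p\geq 1$. View $G*\Z$ as an HNN extension over the trivial group. Subdivide by inserting one orbit of markers into each of the $2p$ cycles. Choose a representative of each new orbit, and assign $p$ of them to each end of the loop in the graph of groups. Let $j_e$ be any order isomorphism between these two sets of $p$ points. This determines $j_{\bar e}$. On the quotient, $j$ cyclically permutes all $2p$ markers, so $\tau$ has one cycle. Apply Theorem \ref{splice thm} and Remark \ref{one orbit rk}.
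\end{proof}

\begin{proposition}\label{merge prop}
In the setting of Corollary \ref{hom cor}, suppose that $\bar G$ is non-elementary. Suppose also that some edge $e$, from $v$ to $w$, has $\phi(G_v)=\phi(G_w)=\bar G$, with $\phi(G_e)$ of infinite index. Then $G$ has a quasiconvex circular order if and only if $\chi(G)$ is odd.
\end{proposition}

\begin{proof}
By Theorem \ref{parity thm} and Remark \ref{one orbit rk}, it is enough to find a datum with at most two cycles. Start from the datum of Corollary \ref{hom cor}, with $A_v=A_w=\bar\Omega$.

\smallskip
\noindent\textit{Step 1: a move.} Let $f$ be any edge and $m\in M_f$. Let $V$ be the block of $M_f$ preceding $m$, and $W$ the block of $M_{\bar f}$ following $j(m)$. Insert a new marker $n$ of $f$ into $V$, and a new marker $n'$ of $\bar f$ into $W$, each between two new ordinary points. Redefine $j$ by
$$n\mapsto j(m),\qquad m\mapsto n',\qquad n'\mapsto n,$$
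and extend equivariantly. Since $G_f$ permutes the blocks freely, this is again a splicing datum. It changes the pattern $V_1V_2W_1W_2$ to $V_1W_1V_2W_2$.

Before $j$ is redefined, points inserted just before a point of a cycle belong to that cycle. Redefining $j$ then multiplies $\tau$ on the right by the $3$--cycle $(n\ m\ n')$. We use the move in two ways.
\begin{enumerate}[nosep,label=(\alph*)]
\item If $n$, $m$ and $n'$ lie in three different cycles, these cycles merge.
\item If $n$ lies in a cycle $C$ not containing $m$, and $n'$ is inserted at the very beginning of $W$, then two new points of $W$ are transferred to $C$. The cycles are otherwise unchanged. Symmetrically, by inserting $n$ at the very end of $V$, we transfer two points on that side to the cycle containing $n'$.
\end{enumerate}
Thus (b) makes a cycle that meets the vertex at one end of $f$ meet the other end too. It preserves the number of cycles, and each cycle continues to meet the vertices that it met before.

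\smallskip
\noindent\textit{Step 2: large blocks.} Realize $\bar\Omega$ on the circle, with minimal set $K_0$ as in Remark \ref{boundary rk}. Call an arc of $\bar\Omega$, or of a subdivision of it, \emph{large} if the corresponding open arc of the circle meets $K_0$. Such an arc contains a translate of every component of $O$. Indeed, it contains a point of $K_0$ that is not an endpoint of a component, and distinct translates of any component accumulate there. Hence a large arc of $\Omega_v$ meets every cycle that meets $v$. Since $K_0$ is perfect, a large arc can be cut into two large arcs.

Some block of $A_e$ is large. Otherwise $K_0$ lies in the closure of $A_e$. Its image in $\partial\bar G$ is then a nonempty invariant subset of the limit set of $\phi(G_e)$. So this limit set is all of $\partial\bar G$, which is impossible for a quasiconvex subgroup of infinite index. Our datum therefore has a marker $m\in M_e$ for which both $V$ and $W$ are large.

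\smallskip
\noindent\textit{Step 3: merging.} Suppose there are two distinct cycles $C_1$ and $C_2$ not containing $m$. Apply (b) along shortest paths in $G\backslash T$ until each of them meets $v$ or $w$. These paths do not use $e$. If necessary, apply (b) once at $m$, so that one of the two cycles meets $v$ and the other meets $w$. By Step 2, we can now apply (a) at $e$, reducing the number of cycles by two.

At each move on $e$, Step 2 lets us place the new markers so that one of the pairs $(V_1,W_1)$ and $(V_2,W_2)$ still consists of large blocks. We continue with that pair. So the process can be repeated until at most two cycles remain.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isolated thm}]
By Theorem \ref{general thm}, it suffices to find quasiconvex circular orders.

Take $G$ as in Theorem \ref{exist thm}. By Lemma \ref{restrict lem} we may pass to further finite index subgroups. So we may assume that $G$ embeds in a right-angled Artin group, and hence maps onto $\Z$. Passing to a subgroup of index two, we may assume that $\chi(G)$ is even. Then i) is Lemma \ref{free lem}.

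In ii), the double is hyperbolic by \cite{BF}. Its factors are retracts, so they are quasiconvex. The subgroup $H$ has infinite index, being proper and malnormal, and the Euler characteristic $2\chi(G)-\chi(H)$ is odd. Apply Proposition \ref{merge prop} to the folding map $G*_HG\to G$.

For iii), let $\Lambda$ be the graph, $F_v$ the group at a vertex $v$, $P_\Lambda$ the graph product, and $G_\Lambda$ the kernel. The kernel is torsion-free, and is hyperbolic by \cite{Meier}. It is trivial if $\Lambda$ is complete. Otherwise choose a vertex $v$ that is not adjacent to all the others, and put $\Lambda'=\Lambda\setminus\{v\}$. Consider the action of $G_\Lambda$ on the Bass--Serre tree of
$$P_\Lambda=P_{\Lambda'}*_{P_{\lk v}}(P_{\lk v}\times F_v).$$
A vertex of the second type has the same stabilizer in $G_\Lambda$ as each incident edge. Collapse one such edge at each of these vertices, equivariantly. The quotient graph of groups has $|F_v|$ vertices, with groups conjugate to $G_{\Lambda'}$ in $P_\Lambda$. Its edge groups are conjugate to $G_{\lk v}$, and their number is a multiple of $|F_v|-1$. All these groups have finite index in retracts of $P_\Lambda$, so are quasiconvex. The retraction $P_\Lambda\to P_{\Lambda'}$ maps each vertex group isomorphically onto $G_{\Lambda'}$. By induction, $\chi(G_\Lambda)$ is odd, and by Corollary \ref{hom cor}, $G_\Lambda$ has a quasiconvex ordered set.

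If $\Lambda'$ is complete, then $G_\Lambda$ is free of even rank. Finitely generated free groups have quasiconvex ordered sets, by Corollary \ref{hom cor} with $\bar G$ trivial. So Lemma \ref{free lem} applies.

If $\Lambda'$ is not complete, then $G_{\Lambda'}$ is infinite with odd Euler characteristic, so it is non-elementary. Some $u\in\Lambda'\setminus\lk v$ is not adjacent to another vertex $u'\in\Lambda'$. For otherwise two non-adjacent vertices of $\Lambda'$ would both lie in $\lk v$, and would span an induced $4$--cycle with $v$ and any such $u$. A product of nontrivial elements of $F_u$ and $F_{u'}$ has no nonzero power in $P_{\lk v}$. So $G_{\lk v}$ has infinite index in $G_{\Lambda'}$, and Proposition \ref{merge prop} applies.
\end{proof}

\section{Applications to linear orders}

A \emph{lift} of an ordered $G$--set $\Omega$ is a linearly ordered set $\widetilde\Omega$ with an order-preserving action of $G\times\langle z\rangle$, together with an equivariant identification $\widetilde\Omega/\langle z\rangle=\Omega$. We require that $zx>x$, that the orbits of $z$ be unbounded in both directions, and that every triple $x<y<w<zx$ project to a positively oriented triple.

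\begin{lemma}\label{lift lem}
The ordered sets constructed in the proofs of Theorems \ref{exist thm} and \ref{isolated thm} have lifts.
\end{lemma}

\begin{proof}
A finite ordered set for the trivial group has a lift, and lifts pass to invariant subsets and to subdivisions. Consider a splicing datum in which the sets $\Omega_v$ have equivariant lifts. Suppose the maps $j_e$ lift equivariantly to order isomorphisms that commute with $z$, so that $j_{\bar e}j_e$ is still the predecessor map. Then Step 1 of Theorem \ref{splice thm} can be carried out on the lifts. It gives a linear order covering the spliced circular order. Two ordinary points compare as their projections to the vertex of either one do, so this order is invariant.

Our data satisfy this hypothesis. In Corollary \ref{hom cor} and in the moves of Proposition \ref{merge prop}, the formulas for $j$ apply unchanged to the lifts. In Lemma \ref{free lem} the edge group is trivial, so we may choose any lift of $j_e$.
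\end{proof}

\begin{proof}[Proof of Corollary \ref{cone cor}]
By Lemma \ref{lift lem}, the quasiconvex circular order on $E$ lifts to a left order on $E\times\langle z\rangle$. Let $B$ be the set of elements strictly between $1$ and $z$ whose projection to $E$ has word length at most $D$. This set is finite.

Every positive element has the form $z^ig$ with $i\ge0$ and $1\le g<z$. If $g\ne1$, a sequence given by Lemma \ref{chain lem} lifts to $1=g_0<g_1<\dots<g_\ell=g$. Each $g_r^{-1}g_{r+1}$ lies in $B$. So $B\cup\{z\}$ generates the positive cone. The order is isolated, since it is the only one in which these finitely many elements are positive.
\end{proof}

\section{Further questions}\label{questions sec}

Theorem \ref{parity thm} obstructs quasiconvex orders. We do not know whether the same obstruction holds for all isolated orders.

\begin{question}
Can a torsion-free hyperbolic group with even Euler characteristic have an isolated circular order? In particular, can a closed hyperbolic $3$--manifold group have one?
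\end{question}

The passage to finite index in Theorem \ref{exist thm} is needed in our proof even when the group is already special, because of Theorem \ref{gm thm}.

\begin{question}
If the fundamental group of a compact special cube complex is hyperbolic, nontrivial, and has odd Euler characteristic, must it have a quasiconvex circular order?
\end{question}

Finally, the exponent in Theorem \ref{rigid thm} is the reciprocal of the dimension of the sphere at infinity, which suggests that it may be optimal.

\begin{question}
Can a cocompact lattice in $\Isom(\Hy^n)$, with $n\ge3$, act faithfully on the circle by $C^{1+\alpha}$ diffeomorphisms for some $\alpha>1/(n-1)$?
\end{question}

\end{document}
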